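\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\dg}{\,\mathrm dg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
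\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Matrix coefficients and asymptotic Schur orthogonality]{Growth of matrix
coefficients and asymptotic Schur orthogonality for semisimple $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We split unitary representations of semisimple $p$-adic groups into orthogonal
pieces indexed by points of the Bruhat--Tits building. We deduce that the mean
squares of all matrix coefficients over balls are controlled by vectors of one
fixed level. This proves the asymptotic Schur orthogonality conjecture of
Kazhdan and Yom Din over every non-Archimedean local field. We also show that
all non-zero coefficients of an irreducible unitary representation, tempered or
not, have the same order of growth in mean square.
\end{abstract}
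\maketitle
\tableofcontents

\section{Introduction}

Let $\F$ be a non-Archimedean local field of any characteristic, and let $G$ be
the group of $\F$-points of a connected semisimple $\F$-group. Let $\pi$ be an
irreducible unitary representation of $G$ on a Hilbert space $V$. If $\pi$ is
square-integrable, then its matrix coefficients satisfy Schur's orthogonality
relations. Otherwise the integrals in these relations diverge. Kazhdan and Yom
Din~\cite{KY} proposed to integrate over large balls and to renormalise. Fix a
Haar measure on $G$ and a norm on its Lie algebra, and put
\[
 \mathbf r(g)=\log\max\bigl\{\norm{\Ad g},\norm{\Ad g^{-1}}\bigr\},\qquad
 G_{<r}=\{g\in G:\mathbf r(g)<r\}.
\]

\begin{conjecture}[Kazhdan--Yom Din]\label{conj}
If $\pi$ is tempered, then there are $d\in\N=\{0,1,\dotsc\}$ and $\mathbf f>0$
such that, for all $v_1,v_2,v_3,v_4\in V$,
\[
 \lim_{r\to\infty}\frac1{r^d}\int_{G_{<r}}
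 \inp{\pi(g)v_1}{v_2}\overline{\inp{\pi(g)v_3}{v_4}}\dg
 =\frac1{\mathbf f}\inp{v_1}{v_3}\overline{\inp{v_2}{v_4}}.
\]
\end{conjecture}

The conjecture is stated in~\cite{KY} for Archimedean fields as well. It is
verified there for the spherical tempered principal series of slowest decay,
for $\mathrm{SL}_2(\R)$, and for $\mathrm{PGL}_2(\F)$ when $\F$ has
characteristic zero and odd residual characteristic. For general $G$ over $\F$,
Kazhdan and Yom Din prove the formula for \emph{smooth} vectors. Aubert and La
Rosa~\cite{AL} obtain it for $K$-finite vectors over Archimedean fields. We know
of no further cases for semisimple groups. Similar relations for boundary
representations of hyperbolic groups are due to Boyer and Garncarek~\cite{BG}.

To pass from smooth vectors to all vectors, one needs an upper bound with the
correct power of $r$ and with a constant that does not depend on the vectors.
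The usual tools do not provide this. The constants in the pointwise estimates
of~\cite{CHH} grow with the level of the vectors. So does the radius beyond which
a coefficient agrees with its asymptotic expansion, see~\cite{GLMS}. The
$L^p$-integrability of arbitrary coefficients is studied in~\cite{CHH,SW,Liang},
but an $L^p$-condition does not determine the exponent~$d$.

In this article we prove Conjecture~\ref{conj} for all $\F$, $G$ and $\pi$ as
above. In fact we prove it with Hilbert--Schmidt operators in place of pairs of
vectors (Theorem~\ref{thm:Schur}). It follows that tempered irreducible
representations of $G$ are c-tempered in the sense of~\cite{KY}.

Our upper bound does not need temperedness. For \emph{every} irreducible unitary
representation we find $\kappa\ge0$, $d\in\N$ and $C>0$ such that
\[
 c_{v,w}\,r^d\exp(\kappa r)\le\int_{G_{<r}}\abs{\inp{\pi(g)v}{w}}^2\dg
 \le C\,r^d\exp(\kappa r)\norm v^2\norm w^2
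\]
for all non-zero $v,w\in V$ and large $r$, with $c_{v,w}>0$
(Theorem~\ref{thm:growth}). Both results come from Theorem~\ref{thm:bound}. It
says that the supremum of such integrals over all unit vectors and all balls of
a given radius can already be computed on vectors of minimal level.

The method is taken from the work of Meyer and Solleveld~\cite{MS1,MS2} on the
coefficient systems of Schneider and Stuhler~\cite{SS}. A representation of level
$e$ is spanned by its invariants under certain compact open subgroups $U_x^{(e)}$,
where $x$ runs through the building. Meyer and Solleveld cut the representation
down to convex subsets of the building by means of idempotents in the Hecke
algebra. They show that vectors of a higher level only involve a ball around
the origin, because the remaining contributions cancel
\cite[Lemma~8.2]{MS2}. In this way they bound spaces of invariants of high level
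by data of level~$e$.

We bound integrals of coefficients by data of level $e$ in the same spirit. For
this we refine the cancellation to a family of mutually orthogonal idempotents
$p_z^o$, which depend on an origin $o$ and are indexed by points $z$. The new
observation concerns a change of origin: if $p_y^op_z^{o'}\ne0$, then $y$ and $z$
are the points nearest to $o$ and $o'$ in one and the same convex subcomplex.
Hence $y$ and $z$ are no further apart than $o$ and $o'$. For trees, this kind of
dependence on the origin is familiar from the work of Julg and Valette~\cite{JV}.
Bestvina and Savin~\cite{BS} use contractions towards an origin to prove the
exactness of Schneider--Stuhler complexes, and Bezrukavnikov, Kazhdan and
Varshavsky~\cite{BKV} use the idempotents of~\cite{MS1} to describe the depth
projectors.

One auxiliary result may be of independent use. The nearest point projection
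onto a finite convex subcomplex does not increase distances for any of the
metrics defined by Weyl-invariant norms (Proposition~\ref{prop:nearest}).

\section{Background on the building}\label{sec:background}

This section sets up notation and collects standard facts. General references
are~\cite{BT,Tits}. We assume that $G$ is not compact, since our main results
are classical for compact groups.

\subsection{Metrics}

Let $q$ be the cardinality of the residue field of $\F$. Let $S\subseteq G$ be a
maximal split torus, with centraliser $M$, normaliser $N$, root system $\Phi$
and Weyl group $W=N/M$. Put $\fa=X_*(S)\otimes\R$.

The building $\B$ of $G$ is a locally finite polysimplicial complex. Its open
polysimplices are called \emph{facets}. The stabiliser $G_x$ of any $x\in\B$ is
compact and open, and a closed chamber meets every $G$-orbit. The standard
apartment $A$ is an affine space under $\fa$, whose walls are level sets of
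roots. The group $N$ acts on $A$ by affine maps with linear parts in $W$. An
element $m\in M$ acts as translation by a vector $\lambda(m)$, and
$\alpha(\lambda(s))=\log_q\abs{\alpha(s)}$ for $s\in S$ and $\alpha\in\Phi$. Any
two facets lie in a common apartment $gA$, and each $g\in G$ agrees on
$A\cap g^{-1}A$ with an element of~$N$.

Let $\nu$ be a $W$-invariant norm on $\fa$. By the facts above,
\[
 \dist_\nu(gx,gy)=\nu(y-x)\qquad(g\in G,\ x,y\in A)
\]
is a well-defined $G$-invariant function on $\B\times\B$. It satisfies the
triangle inequality, compare~\cite{KLM}. Indeed, given $x,y,z\in\B$, retract
$\B$ onto an apartment containing $x$ and $z$. The retraction agrees on each
closed chamber with an element of $G$. So it maps $[x,y]\cup[y,z]$ to a polygonal
path from $x$ to $z$ of $\nu$-length $\dist_\nu(x,y)+\dist_\nu(y,z)$.

We fix a $W$-invariant inner product on $\fa$ and write $\dist$ for the resulting
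metric. All the metrics $\dist_\nu$ are bi-Lipschitz equivalent to it. The words
``geodesic'', ``convex'' and ``nearest'' always refer to $\dist$, which makes
$\B$ a complete CAT(0) space. Thus $\dist(o,\cdot)$ is convex along geodesics. A
non-empty closed convex set $\Sigma$ contains a unique point $\pr_\Sigma(o)$
nearest to $o\in\B$, and $\pr_\Sigma$ is continuous \cite[Chapter~II.2]{BH}.

Let $\Hull(x,z)$ be the intersection of the apartments that contain $x$ and $z$.
It is a finite convex subcomplex. For $x,z\in A$ it equals the intersection of
the closed half-apartments of $A$ that contain $x$ and $z$.

\subsection{The groups of Schneider and Stuhler}

For $x\in\B$ and $e\in\N$, let $U_x^{(e)}$ be the compact open subgroup of $G$
defined in \cite[Section~I.2]{SS}. We need only the following properties. They
are due to Schneider and Stuhler and to Vign\'eras~\cite{Vig}, and are collected
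in and after \cite[Theorem~5.5]{MS2}.

\begin{proposition}\label{prop:U}
Let $e\in\N$ and $x,y,z\in\B$.
\begin{enumerate}
\item $U_x^{(e)}$ fixes $x$ and depends only on the facet containing $x$.
 Moreover, $gU_x^{(e)}g^{-1}=U_{gx}^{(e)}$ for all $g\in G$.
\item If $x$ is in the closure of the facet of $y$, then
 $U_x^{(e)}\subseteq U_y^{(e)}$.
\item If $x\in\Hull(y,z)$, then $U_x^{(e)}\subseteq U_y^{(e)}U_z^{(e)}$.
\item For fixed $x$, the groups $U_x^{(e)}$ form a decreasing neighbourhood basis
 of~$1$.
\end{enumerate}
\end{proposition}

When $e$ is fixed we drop it from the notation, and we write $U_\sigma$ for the
group attached to the points of a facet $\sigma$. Let $\mathcal H(G)$ be the
convolution $*$-algebra of locally constant functions $G\to\mathbb C$ with compact
support. Elements of $G$ act on it as multipliers. Put
$\eps_x=\vol(U_x)^{-1}1_{U_x}\in\mathcal H(G)$, and define $\eps_\sigma$ likewise.
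These are self-adjoint idempotents. Part~(c) gives $\eps_yu\eps_z=\eps_y\eps_z$
for all $u\in U_x$, so that
\begin{equation}\label{eq:between}
 \eps_y\eps_x\eps_z=\eps_y\eps_z\qquad\text{for }x\in\Hull(y,z).
\end{equation}

\begin{definition}
A unitary representation $(\pi,V)$ of $G$ has \emph{level} $e$ if
$\sum_{x\in\B}V^{U_x^{(e)}}$ is dense in $V$.
\end{definition}

An irreducible unitary representation has level $e$ for some $e$, by parts (a)
and (d) above. Bernstein~\cite{Ber} proved that it is admissible, that is,
$\dim V^U<\infty$ for all compact open subgroups $U$. Hence its smooth vectors
form an algebraically irreducible representation.

\subsection{The Cartan decomposition}

Let $x_0\in A$ be a special vertex and let $K=G_{x_0}$. The map $\lambda$ sends
$M$ onto a lattice $\Lambda\subseteq\fa$, with kernel $M^0=M\cap K$. Choose
positive roots, let $\Lambda^+$ be the monoid of dominant elements of $\Lambda$,
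and pick $m_\mu\in M$ with $\lambda(m_\mu)=\mu$. Then
\begin{equation}\label{eq:Cartan}
 G=\bigsqcup_{\mu\in\Lambda^+}Km_\mu K,\qquad
 \vol(Km_\mu K)=c(\mu)\delta(\mu).
\end{equation}
Here $\delta\colon\Lambda\to\R_{>0}$ is the modulus character of a minimal
parabolic subgroup, and $c(\mu)>0$ depends only on the set of roots that vanish
on $\mu$; see \cite[3.3.3]{Tits}, \cite[Section~3.2]{Mac} and
\cite[Section~1]{Par}. We put
\[
 \nu_0(\mu)=\log(q)\max_{\alpha\in\Phi}\abs{\alpha(\mu)},\qquad
 \ell(g)=\dist_{\nu_0}(x_0,gx_0).
\]
The function $\ell$ is subadditive, symmetric and $K$-biinvariant. There is a
constant $c_0$ with
\begin{equation}\label{eq:radius}
 \abs{\mathbf r(g)-\ell(g)}<c_0\qquad\text{for all }g\in G.
\end{equation}
On $S$ this is clear from the weight decomposition of the Lie algebra. It extends
to $G$ by~\eqref{eq:Cartan}, because $M/S$ is compact and both functions are
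subadditive, symmetric and bounded on compact sets.

Finally, let $\pi$ be tempered, that is, weakly contained in the regular
representation. For smooth vectors $v,w$ there are $C,n_0\ge0$ with
\begin{equation}\label{eq:HC}
 \abs{\inp{\pi(g)v}{w}}^2\le C\,\delta(\mu)^{-1}(1+\nu_0(\mu))^{n_0}
 \qquad\text{for }\mu\in\Lambda^+,\ g\in Km_\mu K,
\end{equation}
by \cite[Theorem~2]{CHH} and \cite[Lemme~II.1.1]{Wal}.

\section{Nearest points in the building}

In a CAT(0) space, nearest point projections do not increase distances. This
would suffice for tempered representations, where the radius of a ball matters
only up to a constant factor. For the other representations we need the same
statement for $\dist_{\nu_0}$. It holds because the walls come from a reflection
group.

\begin{proposition}\label{prop:nearest}
Let $\Sigma\subseteq\B$ be a non-empty finite convex subcomplex and let $\nu$ be a
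$W$-invariant norm on $\fa$. Then
\[
 \dist_\nu\bigl(\pr_\Sigma(o),\pr_\Sigma(o')\bigr)\le\dist_\nu(o,o')
 \qquad\text{for all }o,o'\in\B.
\]
\end{proposition}

\begin{proof}
Put $L=\dist_\nu(o,o')$ and let $(o_t)_{t\in[0,1]}$ be the geodesic from $o$ to
$o'$, so that $\dist_\nu(o_s,o_t)=L\abs{s-t}$. The path $z_t=\pr_\Sigma(o_t)$ is
continuous. For a closed chamber $\overline C$ and a facet
$\sigma\subseteq\Sigma$, let
\[
 I(C,\sigma)=\{t\in[0,1]:o_t\in\overline C,\ z_t\in\sigma\}.
\]
Finitely many of these sets cover $[0,1]$.

Fix $C$ and $\sigma$. After applying an element of $G$, we may assume that both
lie in $A$. The facet $\sigma$ is open in its affine span. For $t\in I(C,\sigma)$
the point $z_t$ minimises the distance to $o_t$ on $\sigma$, so it is the
orthogonal projection of $o_t$ onto this span. The span is the intersection of
the walls containing $\sigma$. Its direction is therefore the fixed space of the
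subgroup $W_\sigma\subseteq W$ generated by the corresponding reflections. Hence
\[
 z_t-z_s=\frac1{\abs{W_\sigma}}\sum_{w\in W_\sigma}w(o_t-o_s)
 \qquad\text{for }s,t\in I(C,\sigma).
\]
Since $\nu$ is a $W$-invariant norm, we get $\dist_\nu(z_s,z_t)\le L\abs{s-t}$.
By continuity this inequality holds for $s,t$ in the closure of $I(C,\sigma)$.

Let $T\in[0,1]$ be maximal with $\dist_\nu(z_0,z_T)\le LT$. If $T<1$, then one of
the sets $I(C,\sigma)$ contains a sequence that decreases strictly to $T$. For a
member $t$ of this sequence, the triangle inequality yields
$\dist_\nu(z_0,z_t)\le LT+L(t-T)$. This contradicts the choice of $T$. So $T=1$.
\end{proof}

\section{The idempotents \texorpdfstring{$p_z^o$}{p(z,o)}}

We fix $e\in\N$ throughout this section. For $z\in\B$, let
$\mathcal A_z\subseteq\mathcal H(G)$ consist of the $U_z$-biinvariant functions
supported in $G_z$. As $U_z$ is normal in $G_z$, this is the group algebra of the
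finite group $G_z/U_z$. In particular, it is a finite-dimensional C$^*$-algebra
with unit $\eps_z$. If $\tau$ is a facet with $z\in\overline\tau$, then
$U_z\subseteq U_\tau\subseteq G_z$ by Proposition~\ref{prop:U}. Thus
$\eps_\tau\in\mathcal A_z$.

\begin{definition}
Let $o,z\in\B$. A facet $\tau$ \emph{descends from $z$ to $o$} if
$z\in\overline\tau$ and $\dist(o,\overline\tau)<\dist(o,z)$. Let
$s_z^o\in\mathcal A_z$ be the sum of the $\eps_\tau$ over the finitely many such
facets. We define $p_z^o\in\mathcal A_z$ as the spectral projection of $s_z^o$ for
the eigenvalue~$0$.
\end{definition}

Since $s_z^o$ is a sum of positive elements, we have
\begin{equation}\label{eq:p}
 \eps_\tau p_z^o=0\quad\text{if $\tau$ descends from $z$ to $o$,}
 \qquad\text{and}\qquad \eps_z-p_z^o\in s_z^o\mathcal A_z.
\end{equation}
The construction is equivariant:
\begin{equation}\label{eq:equivariant}
 gp_z^og^{-1}=p_{gz}^{go}\qquad\text{for all }g\in G.
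\end{equation}
Let $\sigma$ be the facet containing $z$. If $z\ne\pr_{\overline\sigma}(o)$, then
$\sigma$ itself descends, and $p_z^o=0$. So each facet contains at most one point
$z$ with $p_z^o\ne0$, and a bounded set contains only finitely many.

\begin{example}
Suppose that $\B$ is a tree and that $o$ is a vertex. Then $p_o^o=\eps_o$. For any
other vertex $z$ we have $p_z^o=\eps_z-\eps_\tau$, where $\tau$ is the first edge
of $[z,o]$. All remaining $p_z^o$ vanish. The sum of the $p_z^o$ over a finite
subtree $\Sigma\ni o$ is the idempotent
$\sum_{\sigma\subseteq\Sigma}(-1)^{\dim\sigma}\eps_\sigma$ of~\cite{MS1}. In higher
rank, $p_z^o$ can also be non-zero at points that are not vertices.
\end{example}

The next lemma is our version of the cancellation in \cite[Lemma~8.2]{MS2}.

\begin{lemma}\label{lem:cancel}
Let $o,y,z\in\B$. If $\eps_yp_z^o\ne0$, then $z$ is the point of $\Hull(y,z)$
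nearest to~$o$.
\end{lemma}

\begin{proof}
Suppose that $z'\in\Hull(y,z)$ is strictly nearer to $o$ than $z$. By convexity,
all points of the half-open segment $(z,z']$ lie in $\Hull(y,z)$ and are strictly
nearer to $o$ than $z$. An initial piece of this segment lies in a single facet
$\tau$. Then $\tau$ descends from $z$ to $o$, and it meets $\Hull(y,z)$. Now
\eqref{eq:between} and~\eqref{eq:p} give
\[
 \eps_yp_z^o=\eps_y\eps_zp_z^o=\eps_y\eps_\tau\eps_zp_z^o
 =\eps_y\eps_\tau p_z^o=0.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:decomposition}
Let $o,o',y,z\in\B$.
\begin{enumerate}
\item If $p_y^op_z^{o'}\ne0$, then $\dist_\nu(y,z)\le\dist_\nu(o,o')$ for every
 $W$-invariant norm~$\nu$.
\item If $y\ne z$, then $p_y^op_z^o=0$.
\item For any unitary representation $(\pi,V)$ and any $t\ge0$,
 \[
  \sum_{\dist(o,x)\le t}V^{U_x}=\bigoplus_{\dist(o,z)\le t}\pi(p_z^o)V.
 \]
 If $\pi$ has level $e$, then $V$ is the Hilbert direct sum of the subspaces
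 $\pi(p_z^o)V\subseteq V^{U_z}$ for $z\in\B$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Put $\Sigma=\Hull(y,z)$. Since $p_y^op_z^{o'}=p_y^o\eps_yp_z^{o'}$, we have
$\eps_yp_z^{o'}\ne0$. So $z=\pr_\Sigma(o')$ by Lemma~\ref{lem:cancel}. The same
argument for the adjoint $p_z^{o'}p_y^o$ gives $y=\pr_\Sigma(o)$. Now apply
Proposition~\ref{prop:nearest}.

(b) This is the case $o=o'$ of~(a).

(c) The sum on the right is orthogonal by~(b), and it is contained in the sum on
the left. Denote it by $V_t$. It remains to show that $V^{U_\sigma}\subseteq V_t$
for each facet $\sigma$ with $\dist(o,\overline\sigma)\le t$. There are only
finitely many such facets, so we may use induction on
$\dist(o,\overline\sigma)$. Let $z=\pr_{\overline\sigma}(o)$.
Proposition~\ref{prop:U}.(b) and~\eqref{eq:p} show that
\[
 V^{U_\sigma}\subseteq V^{U_z}\subseteq\pi(p_z^o)V+\sum_\tau V^{U_\tau},
\]
where $\tau$ runs through the facets that descend from $z$ to $o$. These satisfy
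$\dist(o,\overline\tau)<\dist(o,z)=\dist(o,\overline\sigma)$, so the induction
hypothesis applies to them. The last assertion follows by letting $t\to\infty$.
\end{proof}

\section{A bound for arbitrary matrix coefficients}

Fix $e\in\N$ and a $W$-invariant norm $\nu$. For $y,z\in\B$ and $r\ge0$ let
\[
 B_r(y,z)=\{g\in G:\dist_\nu(y,gz)\le r\}.
\]
This is a compact open set, invariant under $G_y$ on the left and under $G_z$ on
the right. For a unitary representation $(\pi,V)$ we define
\begin{align*}
 a_\pi(r)&=\sup_{y,z\in\B}\ \sup_{v,w}\int_{B_r(y,z)}\abs{\inp{\pi(g)v}{w}}^2\dg,\\
 b_\pi(r)&=\sup_{y,z\in\B}\int_{B_r(y,z)}
   \norm{\pi(\eps_yg\eps_z)}_{\HS}^2\dg.
\end{align*}
In the first line, $v$ and $w$ run through the unit balls of $V^{U_z}$ and
$V^{U_y}$, respectively. In the second, $\norm{\cdot}_{\HS}$ is the
Hilbert--Schmidt norm. Both quantities involve only vectors of level~$e$.

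\begin{theorem}\label{thm:bound}
Let $(\pi,V)$ be a unitary representation of level $e$, not necessarily
irreducible. Let $o,o'\in\B$ and $r\ge0$.
\begin{enumerate}
\item For all $v,w\in V$,
 \[
  \int_{B_r(o,o')}\abs{\inp{\pi(g)v}{w}}^2\dg\le a_\pi(r)\norm v^2\norm w^2.
 \]
\item If $\pi$ is admissible and $f\in L^2(G)$ vanishes outside $B_r(o,o')$, then
 \[
  \norm{\pi(f)}_{\HS}^2\le b_\pi(r)\norm f_2^2.
 \]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f\in L^2(G)$ vanish outside $B_r(o,o')$, and put
$f_{yz}=p_y^o*f*p_z^{o'}$. Since $G$ is unimodular, left and right convolution
with a self-adjoint idempotent are commuting orthogonal projections on $L^2(G)$.
By Theorem~\ref{thm:decomposition}.(b), the projections $f\mapsto f_{yz}$ for
different pairs $(y,z)$ are mutually orthogonal. Hence
\begin{equation}\label{eq:Bessel}
 \sum_{y,z}\norm{f_{yz}}_2^2\le\norm f_2^2.
\end{equation}

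We claim that $f_{yz}$ vanishes outside $B_r(y,z)$. We have
$f_{yz}=\int f(g)\,p_y^ogp_z^{o'}\dg$, so it suffices to consider the function
$p_y^ogp_z^{o'}$ for $g\in B_r(o,o')$. By~\eqref{eq:equivariant} it equals
$p_y^op_{gz}^{go'}g$. If it is non-zero, then
Theorem~\ref{thm:decomposition}.(a) gives
\[
 \dist_\nu(y,gz)\le\dist_\nu(o,go')\le r.
\]
In that case its support lies in $G_ygG_z\subseteq B_r(y,z)$. This proves the
claim.

(a) Put $v_z=\pi(p_z^{o'})v\in V^{U_z}$ and $w_y=\pi(p_y^o)w\in V^{U_y}$. By
Theorem~\ref{thm:decomposition}.(c), $v=\sum_zv_z$ and $w=\sum_yw_y$ are
orthogonal sums. The claim and the Cauchy--Schwarz inequality yield
\[
 \abs{\inp{\pi(f)v_z}{w_y}}
 =\Bigl|\int_{B_r(y,z)}f_{yz}(g)\inp{\pi(g)v_z}{w_y}\dg\Bigr|
 \le a_\pi(r)^{1/2}\norm{f_{yz}}_2\norm{v_z}\norm{w_y}.
\]
We sum over $y$ and $z$, apply Cauchy--Schwarz again and use~\eqref{eq:Bessel}.
The result is
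\[
 \abs{\inp{\pi(f)v}{w}}\le a_\pi(r)^{1/2}\norm f_2\norm v\norm w.
\]
Now let $f$ be the complex conjugate of $g\mapsto\inp{\pi(g)v}{w}$, restricted to
$B_r(o,o')$. Then the left hand side equals $\norm f_2^2$, and (a) follows.

(b) The function $f_{yz}$ is left $U_y$-invariant and right $U_z$-invariant.
Therefore
\[
 \pi(p_y^o)\pi(f)\pi(p_z^{o'})=\pi(f_{yz})
 =\int_{B_r(y,z)}f_{yz}(g)\,\pi(\eps_yg\eps_z)\dg.
\]
By Cauchy--Schwarz, $\norm{\pi(f_{yz})}_{\HS}^2\le b_\pi(r)\norm{f_{yz}}_2^2$.
Theorem~\ref{thm:decomposition}.(c) shows that
$\norm{\pi(f)}_{\HS}^2=\sum_{y,z}\norm{\pi(f_{yz})}_{\HS}^2$. Together
with~\eqref{eq:Bessel}, this proves~(b).
\end{proof}

By the definition of $a_\pi(r)$, no smaller constant works in (a) for all $o$
and~$o'$.

\section{The growth of matrix coefficients}

From now on $(\pi,V)$ is an irreducible unitary representation and $\nu=\nu_0$.
We write $\varphi\asymp\psi$ if $\varphi/\psi$ is bounded above and below by
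positive constants.

\subsection{Smooth vectors}

The growth of smooth coefficients is governed by standard asymptotics. For
tempered $\pi$, the result of this subsection is contained in~\cite{KY}. We
include a proof that covers all $\pi$.

\begin{lemma}\label{lem:sequence}
Let $(s_n)_{n\in\N}$ be a non-decreasing sequence of positive numbers such that
$\sum s_nt^n$ is a rational function. Then there are $\beta\ge1$ and $d\in\N$ with
$s_n\asymp n^d\beta^n$ for $n\ge1$. If $\beta=1$, then $s_n/n^d$ converges to a
positive number.
\end{lemma}

\begin{proof}
For large $n$, $s_n$ is a sum of polynomials in $n$ times exponentials.
Collecting the terms of largest order, we get
\[
 s_n=n^d\beta^n\bigl(u_n+o(1)\bigr),\qquad u_n=\sum_{j=1}^Jc_j\zeta_j^n,
\]
with $\beta>0$, $J\ge1$, $c_j\ne0$, and distinct $\zeta_j$ of absolute value~$1$.
Since $s_n\ge s_0>0$, we have $\beta\ge1$. The upper bound is clear. The
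Vandermonde matrix $(\zeta_j^{-i})_{0\le i<J,\,1\le j\le J}$ is invertible, and the
length of the vector $(c_j\zeta_j^n)_j$ is independent of $n$. So
$\max_{0\le i<J}\abs{u_{n-i}}$ is bounded away from zero. As $s_n\ge s_{n-i}$, this
gives the lower bound.

Let $\beta=1$. Then $u_{n+1}-u_n$ differs by $o(1)$ from the non-negative number
$(s_{n+1}-s_n)/n^d$. The Ces\`aro means of $u_{n+1}-u_n$ tend to $0$ because $(u_n)$
is bounded. Hence so do the Ces\`aro means of $\abs{u_{n+1}-u_n}$. But the Ces\`aro
means of $\zeta_j^{-n}(u_{n+1}-u_n)$ tend to $c_j(\zeta_j-1)$. Thus $J=1$ and
$\zeta_1=1$, and $s_n/n^d\to c_1$. This limit is positive by the lower bound.
\end{proof}

Let $e\in\N$, put $U=U_{x_0}^{(e)}$, and let $\eps$ be the corresponding
idempotent. We define
\[
 \Psi_e(r)=\int_{\ell(g)\le r}\norm{\pi(\eps g\eps)}_{\HS}^2\dg.
\]

\begin{proposition}\label{prop:smooth}
Suppose that $V^U\ne0$. Then there are $\kappa\ge0$ and $d\in\N$ with
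$\Psi_e(r)\asymp r^d\exp(\kappa r)$ for $r\ge1$. If $\kappa=0$, then
$\Psi_e(r)/r^d$ converges to a positive number as $r\to\infty$.
\end{proposition}

\begin{proof}
For $m\in M$ let $T_m$ be the operator $\pi(\eps m\eps)$ on the finite-dimensional
space $V^U$. Suppose that $\mu=\lambda(m)$ and $\mu'=\lambda(m')$ are dominant.
Then no root takes values of opposite signs on $\mu$ and $\mu'$, so
$x_0+\mu\in\Hull(x_0,x_0+\mu+\mu')$. By~\eqref{eq:between},
\[
 \eps m\eps m'\eps=\eps_{x_0}\eps_{mx_0}\eps_{mm'x_0}\,mm'
 =\eps_{x_0}\eps_{mm'x_0}\,mm'=\eps mm'\eps.
\]
That is, $T_mT_{m'}=T_{mm'}$.

Let $E$ be the space of endomorphisms of $V^U$ that commute with $M^0$. For
$\mu\in\Lambda^+$ and $X\in E$, put $\theta_\mu(X)=\delta(\mu)T_mXT_m^*$, where
$\lambda(m)=\mu$. The group $M^0$ is normal in $M$ and normalises $U$. Hence
$\theta_\mu(X)$ does not depend on the choice of $m$ and belongs to $E$. Thus
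$\theta$ is a representation of the monoid $\Lambda^+$ on $E$. Since $K$
normalises $U$, the integrand in $\Psi_e$ is $K$-biinvariant.
So~\eqref{eq:Cartan} gives
\[
 \Psi_e(r)=\sum_{\mu\in\Lambda^+,\ \nu_0(\mu)\le r}c(\mu)\tr\theta_\mu(1).
\]

As $\lambda(S)$ has finite index in $\Lambda$, there is an integer $k>0$ such that
$h=k\nu_0/\log q$ takes integer values on $\Lambda$. We subdivide the dominant
cone into finitely many relatively open, rational simplicial cones, such that each
lies in a single open face and $h$ is linear on its closure. This partitions
$\Lambda^+$ into finitely many sets
\[
 \mu_0+\N\mu_1+\dotsb+\N\mu_j\qquad
 (\mu_i\in\Lambda^+,\ \mu_1,\dotsc,\mu_j\text{ linearly independent}),
\]
on each of which $c$ is constant and
$h(\mu_0+\sum n_i\mu_i)=h(\mu_0)+\sum n_ih(\mu_i)$. Such a set contributes
\[
 c(\mu_0)\,t^{h(\mu_0)}\tr\Bigl(\theta_{\mu_0}\prod_{i=1}^j
 \bigl(\mathrm{id}_E-t^{h(\mu_i)}\theta_{\mu_i}\bigr)^{-1}(1)\Bigr)
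\]
to the power series $\sum_{\mu\in\Lambda^+}c(\mu)\tr\theta_\mu(1)\,t^{h(\mu)}$. So
this series is a rational function of $t$. Dividing it by $1-t$, we obtain the
generating function of $s_n=\Psi_e(n\log(q)/k)$. This sequence is non-decreasing,
and $s_0=\vol(K)\dim V^U>0$. Since $\Psi_e(r)=s_{\lfloor kr/\log q\rfloor}$,
Lemma~\ref{lem:sequence} finishes the proof.
\end{proof}

\subsection{Arbitrary vectors}

\begin{theorem}\label{thm:growth}
Let $(\pi,V)$ be an irreducible unitary representation of $G$. There are
$\kappa\ge0$, $d\in\N$ and $C>0$ with the following properties.
\begin{enumerate}
\item If $r\ge1$ and $f\in L^2(G)$ vanishes outside $G_{<r}$, then
 \[
  \norm{\pi(f)}_{\HS}^2\le C\,r^d\exp(\kappa r)\norm f_2^2.
 \]
\item For all $v,w\in V$ and $r\ge1$,
 \[
  \int_{G_{<r}}\abs{\inp{\pi(g)v}{w}}^2\dg
  \le C\,r^d\exp(\kappa r)\norm v^2\norm w^2.
 \]
\item If $v,w\in V$ are non-zero, then there is $c_{v,w}>0$ such that the integral
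 in \textup{(b)} is at least $c_{v,w}\,r^d\exp(\kappa r)$ for all sufficiently
 large~$r$.
\item $\pi$ is tempered if and only if $\kappa=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $\pi$ have level $e$. Choose a closed chamber $\Omega$ that contains $x_0$,
and let $D$ be its diameter for $\dist_{\nu_0}$. The integral in the definition of
$b_\pi(r)$ does not change if we replace $y$ and $z$ by $g_1y$ and $g_2z$ with
$g_1,g_2\in G$. So it suffices to consider $y,z\in\Omega$. For these,
$\ell\le r+2D$ on $B_r(y,z)$. Choose $e'$ with $U_{x_0}^{(e')}\subseteq U_y^{(e)}$
for all $y\in\Omega$. Then $V$ has non-zero $U_{x_0}^{(e')}$-invariants, and
\[
 b_\pi(r)\le\Psi_{e'}(r+2D).
\]
Let $\kappa$ and $d$ be the exponents of $\Psi_{e'}$ in
Proposition~\ref{prop:smooth}. We have $G_{<r}\subseteq B_{r+c_0}(x_0,x_0)$
by~\eqref{eq:radius}. Now (a) follows from Theorem~\ref{thm:bound}.(b).

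(b) Apply (a) to the complex conjugate $f$ of the coefficient, restricted to
$G_{<r}$, and use
$\norm f_2^2=\inp{\pi(f)v}{w}\le\norm{\pi(f)}_{\HS}\norm v\norm w$.

(c) Choose an open subgroup $U'\subseteq K$ so small that the averages $v'$ and $w'$
of $v$ and $w$ over $U'$ are non-zero. The coefficient of $(v',w')$ is an average
of two-sided $U'$-translates of the coefficient of $(v,w)$. Since $\ell$ is
$U'$-biinvariant,
\[
 \int_{\ell(g)\le r}\abs{\inp{\pi(g)v'}{w'}}^2\dg
 \le\int_{\ell(g)\le r}\abs{\inp{\pi(g)v}{w}}^2\dg.
\]
The smooth vectors form an algebraically irreducible representation. So each of
the finitely many coefficients that make up $\Psi_{e'}$ is a finite linear
combination of two-sided translates of the coefficient of $(v',w')$. A fixed
translation changes $\ell$ by a bounded amount. Using~\eqref{eq:radius} as well, we
find $C',c'>0$ with
\[
 \Psi_{e'}(r)\le C'\int_{G_{<r+c'}}\abs{\inp{\pi(g)v}{w}}^2\dg
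 \qquad\text{for all }r\ge0.
\]
The lower bound for $\Psi_{e'}$ now gives~(c).

(d) If $\pi$ is tempered, then $\Psi_{e'}$ grows at most polynomially by
\eqref{eq:Cartan} and~\eqref{eq:HC}. So $\kappa=0$. For the converse we use the
familiar spectral radius argument. Let $\kappa=0$, let $\rho$ be the left regular
representation, and let $\varphi=f^**f$ with $f\in\mathcal H(G)$. There is
$r_0\ge1$ such that the convolution power $\varphi^n$ is supported in $G_{<nr_0}$
for all $n\ge1$. By~(a),
\[
 \norm{\pi(\varphi)}^n=\norm{\pi(\varphi^n)}
 \le C^{1/2}(nr_0)^{d/2}\norm{\rho(\varphi)}^{n-1}\norm{\varphi}_2.
\]
Taking $n$th roots and letting $n\to\infty$, we get
$\norm{\pi(f)}\le\norm{\rho(f)}$. So $\pi$ is tempered.
\end{proof}

By (b) and (c), the exponents $\kappa$ and $d$ depend only on $\pi$. In particular,
they are the exponents of every non-zero $\Psi_e$.

\section{Asymptotic orthogonality}

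Let $\HS(V)$ be the Hilbert space of Hilbert--Schmidt operators on $V$. For $X$ of
finite rank, put $c_X(g)=\tr(\pi(g)X)$. For $f\in L^2(G)$ with compact support,
\[
 \Bigl|\int_Gf(g)c_X(g)\dg\Bigr|=\abs{\tr(\pi(f)X)}
 \le\norm{\pi(f)}_{\HS}\norm X_{\HS}.
\]
Hence Theorem~\ref{thm:growth}.(a) implies
\begin{equation}\label{eq:uniform}
 \int_{G_{<r}}\abs{c_X(g)}^2\dg\le C\,r^d\exp(\kappa r)\norm X_{\HS}^2
 \qquad\text{for }r\ge1.
\end{equation}
So $X\mapsto c_X$ extends by continuity to a map from $\HS(V)$ to the locally
square-integrable functions on $G$, and \eqref{eq:uniform} holds for all
$X\in\HS(V)$.

\begin{theorem}\label{thm:Schur}
Let $(\pi,V)$ be a tempered irreducible unitary representation of $G$, and let $d$
be as in Theorem~\textup{\ref{thm:growth}}. There is $\mathbf f>0$ such that
\[
 \lim_{r\to\infty}\frac1{r^d}\int_{G_{<r}}c_X(g)\overline{c_Y(g)}\dg
 =\frac1{\mathbf f}\tr(XY^*)\qquad\text{for all }X,Y\in\HS(V).
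\]
In particular, Conjecture~\textup{\ref{conj}} holds over every non-Archimedean
local field.
\end{theorem}

Given~\eqref{eq:uniform}, this follows by approximation from the theorem of
Kazhdan and Yom Din for smooth vectors. We give a direct proof, which uses the
F{\o}lner argument of~\cite{KY}.

\begin{proof}
Let $Q_r(X,Y)$ be the expression under the limit. Since $\kappa=0$, the
sesquilinear forms $Q_r$ for $r\ge1$ are uniformly bounded by~\eqref{eq:uniform}.
So they are relatively compact for pointwise convergence. Let $Q$ be a limit point
as $r\to\infty$.

Choose $e$ such that $U=U_{x_0}^{(e)}$ has non-zero invariants in $V$, and let
$\eps$ be its idempotent. By Proposition~\ref{prop:smooth},
$\gamma_e=\lim\Psi_e(r)/r^d$ exists and is positive. Let $X=\pi(\eps)X\pi(\eps)$,
so that $\abs{c_X(g)}\le\norm X_{\HS}\norm{\pi(\eps g\eps)}_{\HS}$. For
$g_1,g_2\in G$, put $X'=\pi(g_2)X\pi(g_1)$. Then $c_{X'}(g)=c_X(g_1gg_2)$. The
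symmetric difference of $G_{<r}$ and $g_1G_{<r}g_2$ lies in the set where
$r-c<\ell\le r+c$, with $c=c_0+\ell(g_1)+\ell(g_2)$. Therefore
\[
 \abs{Q_r(X',X')-Q_r(X,X)}
 \le\norm X_{\HS}^2\,\frac{\Psi_e(r+c)-\Psi_e(r-c)}{r^d},
\]
which tends to $0$. As $e$ varies, these operators $X$ form a dense subspace of
$\HS(V)$. So the bounded form $Q$ is invariant under $G\times G$. The unitary
representation of $G\times G$ on $\HS(V)$ is irreducible. By Schur's Lemma,
$Q(X,Y)=\gamma\tr(XY^*)$ for some $\gamma\ge0$.

Let $(X_i)$ be an orthonormal basis of the endomorphisms of $V^U$, viewed as a
subspace of $\HS(V)$. Then $\sum_i\abs{c_{X_i}(g)}^2=\norm{\pi(\eps g\eps)}_{\HS}^2$.
By~\eqref{eq:radius}, $\sum_iQ_r(X_i,X_i)$ lies between $\Psi_e(r-c_0)/r^d$ and
$\Psi_e(r+c_0)/r^d$. Thus $\gamma=\gamma_e/(\dim V^U)^2$. This number is positive and
does not depend on the limit point $Q$. Hence $Q_r$ converges, and the formula
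holds with $\mathbf f=1/\gamma$.

Finally, let $X=\inp{\cdot}{v_2}v_1$ and $Y=\inp{\cdot}{v_4}v_3$. Then
$c_X(g)=\inp{\pi(g)v_1}{v_2}$, $c_Y(g)=\inp{\pi(g)v_3}{v_4}$ and
$\tr(XY^*)=\inp{v_1}{v_3}\overline{\inp{v_2}{v_4}}$. This gives
Conjecture~\ref{conj}.
\end{proof}

\begin{corollary}\label{cor}
Let $\pi$, $d$ and $\mathbf f$ be as in Theorem~\textup{\ref{thm:Schur}}, and let
$v,w\in V$.
\begin{enumerate}
\item For every compact subset $\Omega\subseteq G$,
 \[
  \lim_{r\to\infty}\ \sup_{g_1,g_2\in\Omega}\ \frac1{r^d}
  \int_{G_{<r}\mathbin\triangle g_1G_{<r}g_2}\abs{\inp{\pi(g)v}{w}}^2\dg=0.
 \]
\item For every trace class operator $T$ on $V$,
 \[
  \lim_{r\to\infty}\frac1{r^d}\int_{G_{<r}}\inp{T\pi(g)v}{\pi(g)w}\dg
  =\frac1{\mathbf f}\tr(T)\inp vw.
 \]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The domain of integration lies in $G_{<r+c}\setminus G_{<r-c}$ for some $c$ that
depends only on $\Omega$. After division by $r^d$, the integrals over $G_{<r+c}$ and
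$G_{<r-c}$ have the same limit by Theorem~\ref{thm:Schur}.

(b) For $T$ of rank one this is Conjecture~\ref{conj}. By
Theorem~\ref{thm:growth}.(b) and the singular value decomposition, the expression
under the limit is bounded by $C\norm v\norm w$ times the trace norm of $T$. So the
formula extends to all trace class operators.
\end{proof}

Part~(a) and Theorem~\ref{thm:growth} say that $\pi$ is c-tempered in the sense
of~\cite{KY}, with the balls $G_{<r}$ as F{\o}lner sets. For $T=\pi(f)$ with
$f\in\mathcal H(G)$, part~(b) recovers the character of $\pi$ from the conjugation
averages of any coefficient with $\inp vw\ne0$. For smooth $v$ and $w$, this
character formula is due to Kazhdan and Yom Din.

\section{Conclusion}

We have attached to each point of the building an orthogonal decomposition of any
unitary representation of level $e$. When the point moves, the summands move by at
most the same distance. This reduces mean square estimates for arbitrary vectors
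to estimates at level $e$, with no loss in the constant or the radius. As a
result, all non-zero coefficients of an irreducible unitary representation have
the same order of growth, and the tempered ones satisfy the asymptotic Schur
orthogonality relations.

Our argument relies on the groups $U_x^{(e)}$ and on the identity
\eqref{eq:between}. We know no substitute for these in a real semisimple group, and
we prove nothing about the Archimedean case of the conjecture of Kazhdan and Yom
Din.

\begin{thebibliography}{99}
\bibitem{AL} A.-M. Aubert and A. F. La Rosa, \emph{On Kazhdan--Yom Din asymptotic
 orthogonality for $K$-finite matrix coefficients of tempered representations},
 arXiv preprint (2023).
\bibitem{Ber} I. N. Bernstein, \emph{All reductive $p$-adic groups are tame},
 Funct. Anal. Appl. \textbf{8} (1974), 91--93.
\bibitem{BS} M. Bestvina and G. Savin, \emph{Bounded contractions for affine
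 buildings}, Proc. Amer. Math. Soc. \textbf{148} (2020).
\bibitem{BKV} R. Bezrukavnikov, D. Kazhdan and Y. Varshavsky, \emph{On the depth $r$
 Bernstein projector}, Selecta Math. \textbf{22} (2016), 2271--2311.
\bibitem{BG} A. Boyer and \L. Garncarek, \emph{Asymptotic Schur orthogonality in
 hyperbolic groups with application to monotony}, Trans. Amer. Math. Soc.
 \textbf{371} (2019).
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive
 curvature}, Springer, 1999.
\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local I},
 Publ. Math. IH\'ES \textbf{41} (1972), 5--251.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix
 coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.
\bibitem{GLMS} I. Glazer, E. Lapid, Z. Mao and M. Shusterman, \emph{Linear support
 bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.
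\bibitem{JV} P. Julg and A. Valette, \emph{$K$-theoretic amenability for
 $\mathrm{SL}_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct.
 Anal. \textbf{58} (1984), 194--215.
\bibitem{KLM} M. Kapovich, B. Leeb and J. J. Millson, \emph{Polygons in buildings and
 their refined side lengths}, Geom. Funct. Anal. \textbf{19} (2009), 1081--1100.
\bibitem{KY} D. Kazhdan and A. Yom Din, \emph{On tempered representations}, J. Reine
 Angew. Math. \textbf{788} (2022), 239--280.
\bibitem{Liang} S. Liang, \emph{On Cowling's $L^p$-integrability conjecture for
 Kunze--Stein groups}, arXiv:2609.17052.
\bibitem{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type},
 Ramanujan Institute, Madras, 1971.
\bibitem{MS1} R. Meyer and M. Solleveld, \emph{Resolutions for representations of
 reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647}
 (2010), 115--150.
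\bibitem{MS2} R. Meyer and M. Solleveld, \emph{Characters and growth of admissible
 representations of reductive $p$-adic groups}, J. Inst. Math. Jussieu \textbf{11}
 (2012), 289--331.
\bibitem{Par} J. Parkinson, \emph{Spherical harmonic analysis on affine buildings},
 Math. Z. \textbf{253} (2006), 571--606.
\bibitem{SW} E. Samei and M. Wiersma, \emph{Exotic C$^*$-algebras of geometric
 groups}, J. Funct. Anal. \textbf{286} (2024).
\bibitem{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on
 the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.
\bibitem{Tits} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure
 Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979, 29--69.
\bibitem{Vig} M.-F. Vign\'eras, \emph{Cohomology of sheaves on the building and
 $R$-representations}, Invent. Math. \textbf{127} (1997), 349--373.
\bibitem{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes
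 $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003),
 235--333.
\end{thebibliography}
\end{document}
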